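# Uniformly bounded deviations on the torus and the rational case of the Franks–Misiurewicz conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every torus homeomorphism isotopic to the identity whose rotation set is a non-degenerate segment has bounded deviations in the perpendicular direction. No periodic point, recurrence or smoothness is assumed. The bound depends only on the displacement of the lift and the length of the segment. Together with a theorem of Passeggi and Sambarino, this proves the rational-slope case of the Franks–Misiurewicz conjecture.

## 1. Introduction

Let $f$ be a homeomorphism of $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ isotopic to the identity, and let $F:\mathbb R^2\to\mathbb R^2$ be a lift. The rotation set $\rho(F)$ consists of all limits of sequences $(F^{n_i}z_i-z_i)/n_i$ with $n_i\to\infty$. It is compact and convex [MZ].

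### Previous results

Suppose that $\rho(F)$ is a non-degenerate segment with unit normal $u$, and let $v\in\rho(F)$. The question is whether $\langle F^nz-z-nv,u\rangle$ is bounded. To my knowledge, the known cases are the following; see the survey in [GT, §1].

* The segment has rational slope and contains rational points: Dávalos [D], and Guelman–Koropecki–Tal [GKT] for area-preserving maps.
* The segment has irrational slope and a rational endpoint: Salomão–Tal [ST]. With [D] and [LT], this covers every $f$ that has a periodic point.
* The map $f$ is minimal: Kocsard [K].

When $\rho(F)$ has interior, $F^nz-z$ stays at bounded distance from $n\rho(F)$. This is due to Addas-Zanata [AZ] for $C^{1+\varepsilon}$ diffeomorphisms and to Le Calvez–Tal [LT] in general. In all these statements the bound is allowed to depend on the map. When $\rho(F)$ is a point, deviations can be unbounded in every direction [KT].

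### New results

**Theorem A.** *For all $D,\lambda>0$ there is $M=M(D,\lambda)$ with the following property. Suppose that $\|Fz-z\|\le D$ for all $z$, and that $\rho(F)$ contains a segment of length $\lambda$ perpendicular to the unit vector $u$. Then*
$$\langle F^nz-z,u\rangle\le n\max_{v\in\rho(F)}\langle v,u\rangle+M\qquad(z\in\mathbb R^2,\ n\ge0).$$

Applying this to $u$ and $-u$ answers the question above in full.

**Corollary B.** *Suppose that $\|Fz-z\|\le D$ for all $z$, and that $\rho(F)$ is any segment of length $\lambda>0$, with unit normal $u$. Then*
$$|\langle F^nz-z-nv,u\rangle|\le M(D,\lambda)\qquad(z\in\mathbb R^2,\ n\in\mathbb Z,\ v\in\rho(F)).$$

This removes the periodic point hypothesis of [ST] and the minimality hypothesis of [K]. It also makes the bound uniform in the cases that were known.

Franks and Misiurewicz [FM] conjectured that a non-degenerate rotation segment has a rational endpoint if its slope is irrational, and contains a rational point if its slope is rational. Avila announced a counterexample to the first assertion. The second was known for minimal maps and for extensions of irrational circle rotations [K, KPS]. Passeggi and Sambarino [PS] proved the following: *if $\rho(F)$ is a non-degenerate segment of rational slope with no point of $\mathbb Q^2$, then the deviations perpendicular to it are unbounded.* Corollary B therefore gives:

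**Corollary C.** *If $\rho(F)$ is a non-degenerate segment of rational slope, then it contains a point of $\mathbb Q^2$.*

If $\rho(F)$ contains a disc of diameter $\lambda$, Theorem A applies to every $u$. It then gives $\operatorname{dist}(F^nz-z,n\rho(F))\le M(D,\lambda)$ for $n\ge0$, a uniform version of the theorem of [AZ, LT].

The dependence on $\lambda$ is necessary. For $h\ge1$, conjugate $(x,y)\mapsto(x+h^{-1}\sin2\pi y,\,y)$ by $(x,y)\mapsto(x,\,y+h\sin2\pi x)$. The result has displacement at most $7$, rotation set $[-1/h,1/h]\times\{0\}$, and vertical deviations with supremum $2h$.

### Method

The proof of Theorem A uses only plane topology. Section 3 constructs long continua whose points all escape to the right, or all to the left. Section 4 shows that one very large deviation forces, at each scale in a certain range, an essential simple closed curve of that scale which is almost invariant for a comparable time. Section 5 shows that the strip around such a curve must unfold at some moment, because escaping continua of opposite types have to pass each other inside it. This gives a recursion over scales with summable errors, which contradicts the large deviation.

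The escaping continua come from a classical argument of Birkhoff. Similar sets are used in [D, GKT, K]. The use of chains of disjoint continua and of surgery on arcs was suggested by work on the fine curve graph [BHMMW], although no result of that theory is needed.

## 2. Preliminaries

### Notation

We write $x,y$ for the coordinate functions. A *continuum* is a non-empty compact connected subset of $\mathbb R^2$. Put $\operatorname{osc}_Kh=\sup_Kh-\inf_Kh$. The *span* of $K$ is $|K|=\operatorname{osc}_Kx$.

Let $\#(K,K')$ be the number of $w\in\mathbb Z^2$ with $K\cap(K'+w)\ne\emptyset$. We write $K\perp K'$ when this number is $0$, that is, when the projections to $\mathbb T^2$ are disjoint.

For a linear form $\ell$, the sequence $\max_z\ell(F^nz-z)$ is subadditive. By the definition of $\rho=\rho(F)$,
$$\max_\rho\ell=\lim_{n\to\infty}\frac1n\max_z\ell(F^nz-z)=\inf_{n\ge1}\frac1n\max_z\ell(F^nz-z).\tag{1}$$
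If $h-\ell$ is continuous and $\mathbb Z^2$-periodic, put
$$\omega_h(n)=\operatorname{osc}_{\mathbb R^2}(h\circ F^n-h).$$
Then $\omega_h$ is even and subadditive, and $\omega_h(n)/n\to\operatorname{osc}_\rho\ell$ as $n\to+\infty$.

### Normalization

After conjugating by a symmetry of the square, $\langle\cdot,u\rangle$ is a multiple, with factor in $(0,1]$, of
$$Y=y-\theta x,\qquad|\theta|\le1.$$
The given segment then has span at least $\lambda/\sqrt2$. Let $N=\lceil8/\lambda\rceil$, and replace $F$ by $F^N-(j,0)$ for a suitable integer $j$ with $|j|\le ND$. The new displacement is at most $2ND$. A deviation bound for the new map gives one for the old map, at an extra cost of $2ND$. So, renaming $D$, we assume from now on:

> $D\ge2$ is an integer, $\|Fz-z\|\le D$ for all $z$, and there are $v_\pm\in\rho$ with $\pm x(v_\pm)\ge2$ and $Y(v_+)=Y(v_-)$.

In particular, $F^n$ changes spans by at most $2D|n|$, and $\omega_Y(n)\le4D|n|$. Put
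$$\alpha=\max_\rho Y,\qquad M^*=\sup_{z,\ n\ge0}\big(Y(F^nz-z)-n\alpha\big)\in[0,\infty].$$
We must bound $M^*$ in terms of $D$. By (1), $\min_zY(F^nz-z)\le n\alpha$, so
$$Y(F^nz-z)-n\alpha\le\omega_Y(n)\qquad(n\ge0).\tag{2}$$

### Plane topology

We use three standard facts.

* **(T1)** Each point of a continuum $K$ lies in subcontinua of $K$ of every span in $[0,|K|]$.
* **(T2)** Let $K,K'$ be continua with $x(K)\subset x(K')$. Attach to $K$ an upward and a downward vertical ray, each starting at a point of $K$. Then $K'$ meets the resulting set.
* **(T3)** If two disjoint compact subsets of a square contain its left and right sides respectively, then some arc from the bottom to the top avoids both.

**Lemma 1.** *Let $\ell=y-\vartheta x$, and let $K,K'$ be continua.*

(a) *If $x(K)\subset x(K')$ and $\ell(K')\subset\operatorname{int}\ell(K)$, then $K\cap K'\neq\emptyset$.*

(b) *If $K\perp K'$ and $|K'|\ge|K|+1$, then $\operatorname{osc}_K\ell\le\operatorname{osc}_{K'}\ell+1$.*

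(c) *If $\vartheta$ is rational with reduced denominator $q$, $K\perp K'$ and $|K'|\ge|K|+q$, then $\operatorname{osc}_K\ell\le\operatorname{osc}_{K'}\ell+1/q$.*

*Proof.* For (a), use (T2) with rays starting where $\ell|_K$ is maximal and minimal. If (b) failed, a horizontal and then a vertical integer translation of $K'$ would produce the situation of (a). The same holds for (c): first adjust $\ell(K')$ using $\ell(\mathbb Z^2)=\frac1q\mathbb Z$, and then adjust $x(K')$ by a multiple of $(q,q\vartheta)$. ∎

### Height functions

A *closing arc* is an arc whose endpoints differ by a non-zero integer vector. By compactness, every closing arc contains a minimal one, $e$. This arc projects to an essential simple closed curve, so its endpoints differ by a primitive vector $p$. The set $\Delta=\bigcup_{j\in\mathbb Z}(e+jp)$ is a properly embedded line, and its integer translates are pairwise equal or disjoint.

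Suppose that $p=(q,q')$ with $q\ge1$, and put $\ell_p=y-(q'/q)x$. An essential simple closed curve can be straightened by an ambient isotopy. So there is a homeomorphism $\Phi$ of $\mathbb R^2$ that commutes with $\mathbb Z^2$ and has $\Phi(\Delta)=\mathbb Rp$. We call
$$H=q\,\ell_p\circ\Phi$$
a *height function* of *class* $p$ and *size* $|e|$. It has the following properties.

* We have $q\le|e|$.
* For $w\in\mathbb Z^2$, $H(z+w)=H(z)+q\ell_p(w)$. The form $q\ell_p$ maps $\mathbb Z^2$ onto $\mathbb Z$, with kernel $\mathbb Zp$.
* The sets $H^{-1}(j)$, $j\in\mathbb Z$, are the integer translates of $\Delta$.
* When such a line is followed in the direction of $p$, the coordinate $x$ never falls more than $|e|$ below an earlier value.

For example, $q\ell_p$ is a height function of size $q$, and $y$ is one of size $1$.

**Lemma 2.** *Let $H$ be a height function of class $p$ and size at most $r$, and let $K,K'$ be continua.*

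(a) *If $x(K')$ contains the closed $r$-neighbourhood of $x(K)$, and $H(K)$ contains the closed $1$-neighbourhood of $H(K')$, then $K\cap K'\ne\emptyset$.*

(b) *Suppose that $|K'|\ge|K|+3r$. Suppose also that the numbers $q\ell_p(w)$, for those $w\in\mathbb Z^2$ with $K\cap(K'+w)\neq\emptyset$, lie in an interval of length $t\ge0$. Then*
$$\operatorname{osc}_KH\le\operatorname{osc}_{K'}H+t+4.$$
*If $K\perp K'$, one may take $t=0$.*

*Proof.* (a) The interval $H(K)$ contains integers $i<\min_{K'}H$ and $j>\max_{K'}H$. Take $z\in K\cap H^{-1}(i)$. Attach to $K$ the arc of $H^{-1}(i)$ from $z$ to the lowest point of $H^{-1}(i)$ on the vertical line through $z$. Then attach the downward ray from that point. The added set stays within horizontal distance $r$ of $z$, and $H\le i$ on it. Do the same upwards at level $j$. By (T2), $K'$ meets the resulting set. It misses the added parts, so it meets $K$.

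(b) Let $j$ be an integer such that $H(K)$ contains the closed $1$-neighbourhood of $H(K')+j$. Choose $w$ with $q\ell_p(w)=j$. Since $q\le r$, we can add a multiple of $p$ to $w$ so that (a) applies to $K$ and $K'+w$. So all such $j$ lie in an interval of length $t$. They are the integers of an interval of length $\operatorname{osc}_KH-\operatorname{osc}_{K'}H-2$, if this number is non-negative. Hence this number is at most $t+2$. ∎

## 3. Escaping continua

**Lemma 3.** *For each integer $L\ge1$ there are continua $A_L^\pm$ and $B_L^\pm$ of span $L$ such that, for all $n\ge0$,*
$$\pm x(F^nz-z)\ge n-L\ \text{ on }A_L^\pm,\qquad\pm x(F^{-n}z-z)\ge n-L\ \text{ on }B_L^\pm.\tag{3}$$
*If $K$ is one of these four continua and $H$ is any height function of size at most $L$, then*
$$\operatorname{osc}_KH\le2\omega_H(3L)+6,\qquad\operatorname{osc}_KY\le2\omega_Y(3L)+12D+7.\tag{4}$$

*Proof.* The four cases are exchanged by replacing $F$ with $F^{-1}$ and $x$ with $-x$. We treat $A_L^+$.

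*Step 1: the estimates.* Let $K$ be any continuum with $|K|\le L$ on which $x(F^nz-z)\ge n-L$ for all $n\ge0$. Put $G=F^{3L}$, $\omega=\omega_H(3L)$ and $x_0=\min_Kx$. Write $H(K)=[h-d,h+d]$, and suppose that $d\ge\omega+3$.

By (1), some point $z$ satisfies $x(Gz-z)\le-3L$. After an integer translation of $z$,
$$|H(z)-h|\le1,\qquad x_0+2L<x(z)\le x_0+3L.$$
Let $\Lambda$ be the path that goes vertically from $z$ until $H$ is first an integer, and then follows that level line to the right forever. On $\Lambda$ we have $|H-h|\le2$ and $x>x_0+L$. In particular, $\Lambda\cap K=\emptyset$.

Now $GK\subset\{x\ge x_0+2L\}$ and $x(Gz)\le x_0$. So, for a long initial part $K'$ of $G\Lambda$, the interval $x(K')$ contains the closed $L$-neighbourhood of $x(GK)$. If $H\circ G-H$ has range $[c,c+\omega]$, then
$$H(K')\subset[h+c-2,\ h+c+\omega+2],\qquad H(GK)\supset[h+c-3,\ h+c+\omega+3].$$
By Lemma 2(a), $GK$ meets $G\Lambda$, a contradiction. This proves the first estimate in (4).

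For the second, choose a reduced fraction $q'/q$ with $q\le L$ and $|q'/q-\theta|\le1/L$, and put $p=(q,q')$. Then $\omega_{\ell_p}(3L)\le\omega_Y(3L)+6D$ and $\operatorname{osc}_KY\le\operatorname{osc}_K\ell_p+1$. Apply the first estimate to $H=q\ell_p$.

*Step 2: existence.* Let $O_N$ be the component of the open set
$$\{z:\ x(F^nz)>n\text{ for }0\le n\le N\}$$
that contains a right half-plane. We claim that $\overline{O_N}$ meets $\{x=0\}$.

Suppose not. Then each point of $\partial O_N$ satisfies $x(F^nz)=n$ for some $1\le n\le N$. The connected set $F^{-1}(O_N+(1,0))$ contains no such point, and it meets $O_N$. So it is contained in $O_N$. By iteration, $F^{-k}(O_N)+(k,0)\subset\{x>0\}$ for all $k\ge0$. Since $O_N$ contains a unit square, $\max_zx(F^kz-z)-k$ is bounded above. This contradicts (1) and $x(v_+)\ge2$.

The sets $\overline{O_N}$ are nested, connected, unbounded, and invariant under translation by $(0,1)$. By the claim, they have a common point $z_0$ with $x(z_0)=0$. Consider the closed disc of radius $t$ about $z_0$. The component of $z_0$ in the intersection of this disc with $\overline{O_N}$ reaches the boundary circle. These components decrease with $N$. Their intersection is a continuum $K_t\ni z_0$ of diameter at least $t$, on which $x(F^nz)\ge n$ for all $n\ge0$.

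A subcontinuum of $K_t$ that contains $z_0$ and has span at most $L$ lies in $\{0\le x\le L\}$, so Step 1 applies to it. Taking $H=y$ bounds its diameter independently of $t$. Hence $|K_t|>L$ for large $t$, and (T1) provides $A_L^+$. ∎

A *stable piece* is a continuum on which $x(F^nz)\to+\infty$ at every point, or $x(F^nz)\to-\infty$ at every point, as $n\to+\infty$. Subcontinua, integer translates and images under $F^{\pm1}$ of a stable piece are stable pieces of the same sign. Stable pieces $K,K'$ of opposite signs satisfy $K\perp K'$. In particular, every stable piece is $\perp$ to $A_L^+$ or to $A_L^-$. Note also that $B_L^+\perp B_L^-$.

Define the non-decreasing function
$$W(R)=\sup\{\operatorname{osc}_KY:\ K\text{ a stable piece},\ |K|\le R\}.$$
By Lemma 1(b) and (4), $W(R)$ is bounded in terms of $R$ and $D$ only.

Conversely, the shape of the stable pieces controls the dynamics.

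**Lemma 4.** *Let $1\le n\le R/(20D)$.*

(a) *Let $H$ be a height function of size at most $R/50$. If $\operatorname{osc}_KH\le m$ for every stable piece $K$ of span at most $R$, then $\omega_H(n)\le2m+6$.*

(b) *We have $\omega_Y(n)\le2W(R)+6$.*

*Proof.* Let $A$ be a stable piece of span $R/2$. Then $F^{-n}A$ is a stable piece of span at most $R$.

(a) Let $e$ be the arc defining $H$. Then $|F^ne|+3|e|\le|A|$. If $F^ne$ meets $A+w$, then $e$ meets $F^{-n}A+w$. Since $H$ is constant on $e$, the corresponding numbers $q\ell_p(w)$ lie in an interval of length $m$. Lemma 2(b) gives $\operatorname{osc}_{F^ne}H\le2m+4$.

So $H\circ F^n$ has oscillation at most $2m+5$ on $H^{-1}(\{0,1\})$. This function has no local extrema, and the strip $\{0\le H\le1\}$ is compact modulo $p$. Hence the same bound holds on the strip. The strip projects onto $\mathbb T^2$, which gives (a).

(b) Let $Q=[0,1]^2$ and $m=W(R)$. Translate $A$ by an integer vector so that $x(A)\supset x(F^nQ)$. By Lemma 1(a), $F^nQ$ meets $A+(0,j)$ for all integers $j$ in an open interval of length $\operatorname{osc}_{F^nQ}Y-m$, if this number is positive. For these $j$, the square $Q$ meets $F^{-n}A+(0,j)$. Since $\operatorname{osc}_QY\le2$, any two of them differ by at most $m+2$. Hence $\operatorname{osc}_{F^nQ}Y\le2m+4$, and (b) follows. ∎

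## 4. A large deviation produces almost invariant curves

Put $\Omega(T)=\max_{0\le n\le T}\omega_Y(n)$. Call an integer $T\ge1$ *early* if
$$M^*>4\Omega(T)+24D+16.$$

The first lemma links the backward escaping continua to the forward escaping ones.

**Lemma 5.** *Let $T$ be early, and let $L\ge2$ be an integer with $3L\le T$. Then there are continua $C_1,\dots,C_k$ of span at least $L-1$, with $4\le k\le6$, such that*
$$B_L^+=C_1\perp C_2\perp\dots\perp C_k=A_L^-.$$

*Proof.* Let $d=2\Omega(T)+12D+8$, so that $M^*>2d$. Choose $\beta>\alpha$ so close to $\alpha$ that
$$M_\beta:=\sup_{z,\ n\ge0}\big(Y(F^nz-z)-n\beta\big)>2d.$$
By (1), this supremum is finite and is attained at some pair $(z,n)$. By (2), $n>T\ge3L$. Put $z'=F^nz$.

Consider the image under $F^{-n}$ of the upward vertical ray from $z'$. It starts at $z$. Let $U$ be an initial arc of it with $|U|\le L-1$. Since $x\circ F^n$ is constant on $U$, the periodic function $x\circ F^n-x$ has oscillation less than $L$ on $U$. By (3), this function exceeds $2L$ on $A_L^+$ and is below $-2L$ on $A_L^-$. So $U\perp A_L^+$ or $U\perp A_L^-$. Lemma 1(b) and (4) give $\operatorname{osc}_UY\le d$. The image of the ray is unbounded, so we can take $|U|=L-1$.

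In the same way, the image under $F^n$ of the downward vertical ray from $z$ has an initial arc $V$, starting at $z'$, with $|V|=L-1$ and $\operatorname{osc}_VY\le d$. It satisfies $V\perp B_L^+$ or $V\perp B_L^-$.

We claim that $V\perp U$. Suppose that $\zeta\in V\cap(U+w)$ with $w\in\mathbb Z^2$. Then
$$Y(z+w)\ge Y(z')-2d,\qquad Y(F^n\zeta)\ge Y(z'+w),\qquad Y(F^{-n}\zeta)\le Y(z).$$
It follows that
$$M_\beta\ge Y(F^n\zeta-F^{-n}\zeta)-2n\beta\ge2Y(z'-z)-2d-2n\beta=2M_\beta-2d.$$
This contradicts $M_\beta>2d$.

The required chain is $B_L^+,B_L^-,V,U,A_L^+,A_L^-$, where $B_L^-$ is omitted if $V\perp B_L^+$, and $A_L^+$ is omitted if $U\perp A_L^-$. ∎

The next lemma involves no dynamics. It concerns a long arc that crosses a narrow vertical strip only once.

**Lemma 6.** *Let $R\ge24r>0$ and $x_0\in\mathbb R$. Let $\gamma$ be an arc disjoint from its non-zero integer translates, and let a point $o$ divide it into subarcs $\gamma_-$ and $\gamma_+$. Suppose that*

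* *$\gamma_-$ lies in $\{x<x_0+r\}$ and reaches $\{x=x_0-R\}$;*
* *$\gamma_+$ lies in $\{x>x_0-r\}$ and reaches $\{x=x_0+R\}$.*

*Then there are a closing arc $e$ and an arc $C\subset\gamma_+$ with*
$$|e|\le4r,\qquad R/8-r\le|C|\le R/4,\qquad\#(C,e)\le R/r.$$

*Proof.* We may assume that $x_0=0$.

*An order on the translates.* For a compact interval $I$, an *$I$-traverse* is an arc that joins the two boundary lines of $I\times\mathbb R$ and otherwise lies in its interior. Call $I$ *admissible* for $w\in\mathbb Z^2$ if
$$[-r,r]\subset I-x(w)\subset[-R,R].$$
In that case $\gamma+w$ contains exactly one $I$-traverse $\gamma_w^I$, because any such traverse has $o+w$ as an interior point.

Suppose that $I$ is admissible for two distinct vectors $w,w'$. Write $w\prec w'$ if the left endpoint of $\gamma_w^I$ is below that of $\gamma_{w'}^I$. The traverses are disjoint, so the right endpoints give the same answer. If one endpoint of $I$ is moved and $I$ stays admissible, then by uniqueness the opposite endpoints of the traverses do not move. So $\prec$ does not depend on $I$. It is therefore invariant under integer translations.

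The interval $J=[-R/2,R/2]$ is admissible for all elements of
$$\mathcal B=\{w\in\mathbb Z^2:\ |x(w)|\le R/4\}.$$
So $\prec$ is a total order on $\mathcal B$. We have $0\prec(0,1)$, and only finitely many elements of $\mathcal B$ lie between these two. Let $p$ be the least element of $\mathcal B$ with $0\prec p$ and $|x(p)|\le r$.

*The closing arc.* The interval $I=[-2r,2r]$ is admissible for $0$ and $p$. Let $\Sigma$ be the closed region of $J\times\mathbb R$ between $\gamma_0^J$ and $\gamma_p^J$. Let $Q$ be the closed region of $I\times\mathbb R$ between $\gamma_0^I$ and $\gamma_p^I$. It is a topological square.

The parts of $\gamma_0^J$ and $\gamma_p^J$ that precede their $I$-traverses lie in $\{x<2r\}$. Let $Z_-$ be the union of their intersections with $Q$ and the left side of $Q$. The parts that follow the $I$-traverses lie in $\{x>-2r\}$. Define $Z_+$ from them and the right side of $Q$ in the same way.

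The sets $Z_\pm$ are compact and disjoint. By (T3), there is an arc in $Q$ from $\gamma_0^I$ to $\gamma_p^I$ whose interior misses $\gamma_0^J\cup\gamma_p^J$. This arc lies in $\Sigma$. Adding subarcs of $\gamma_0^I$ and $\gamma_p^I$ gives an arc $e\subset\Sigma\cap(I\times\mathbb R)$ from $o$ to $o+p$.

*The count.* Let $C$ be the arc of $\gamma_+$ from $o$ to its first point with $x=R/8$. Suppose that $C+w$ meets $e$. Then $|x(w)|\le R/8+2r$. So $w$ and $w+p$ belong to $\mathcal B$, and $C+w\subset\gamma_w^J$. Thus $\gamma_w^J$ meets $\Sigma$, which means that $0\preceq w\preceq p$.

Let $w\prec w'$ be two such vectors with $|x(w'-w)|\le r$. By minimality, $p\preceq w'-w$. Hence $w+p\preceq w'\preceq p$, which forces $w=0$. So the first coordinates of the non-zero vectors in question are pairwise more than $r$ apart. Therefore $\#(C,e)\le R/(2r)+2\le R/r$. ∎

**Proposition 7.** *There is $m_1=m_1(D)$ with the following property. If $T$ is early and $s\in[1,T]$, then there is a height function $H$ of size at most $s$ such that*
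$$\omega_H(n)\le m_1(1+n/s)\qquad(n\ge0).$$

*Proof.* If $s$ is bounded in terms of $D$, then $H=y$ works. So we assume throughout that $s$ is large in terms of $D$. Put $\varepsilon=10^{-3}$.

*Step 1: a scale.* Let $X(n)=\max_zx(F^nz-z)$. By (1), $2n\le X(n)\le Dn$. The non-negative numbers
$$\frac{2X(n)-X(2n)}n=2\left(\frac{X(n)}n-\frac{X(2n)}{2n}\right)$$
telescope along $n_0,2n_0,4n_0,\dots$, with sum at most $2D$. So one of the first $N=2D\varepsilon^{-9}+1$ of them is less than $\varepsilon^9$. Taking $n_0=\lfloor2^{-N-1}s\rfloor$, we find an integer $L$ with
$$2^{-N-2}s\le L\le s/4,\qquad2X(L)-X(2L)<\varepsilon^9L.$$
Put $R=\varepsilon^7L$ and $r=\varepsilon^9L$. Let $C_1,\dots,C_k$ be given by Lemma 5.

*Step 2: two arcs through one point.* Choose $z$ with $x(F^Lz-F^{-L}z)=X(2L)$, and put $x_0=x(z)$. Both $x(F^Lz)-x_0$ and $x_0-x(F^{-L}z)$ are at least $X(2L)-X(L)$, which exceeds $X(L)-r$.

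Take the image under $F^{-L}$ of the rightward horizontal ray from $F^Lz$. Let $K_+$ be its initial arc, from $z$ to the first point with $x=x_0+R$. For $\zeta\in K_+$ we have $x(F^L\zeta)>x_0+X(L)-r$. Hence
$$x(\zeta)>x_0-r,\qquad x(F^L\zeta-\zeta)>X(L)-r-R>0.$$
By (3), the last inequality gives $K_+\perp A_L^-$.

Likewise, take the image under $F^L$ of the leftward horizontal ray from $F^{-L}z$. Let $K_-$ be its initial arc, from $z$ to the first point with $x=x_0-R$. For $\zeta\in K_-$ we have $x(\zeta)<x_0+r$ and $x(F^{-L}\zeta-\zeta)<0$. So $K_-\perp B_L^+$. Altogether,
$$K_-\perp C_1\perp\dots\perp C_k\perp K_+,\qquad z\in K_-\cap K_+,\qquad|K_\pm|\le2R.$$

*Step 3: a short closing arc.* We claim that there are a closing arc $e$ and a continuum $C$, with $C\perp C_i$ for some $i$, such that
$$R/10\le|C|\le\varepsilon L,\qquad|e|\le|C|/100,\qquad\#(C,e)\le10^6.\tag{5}$$
For $1\le i\le k$, choose a subcontinuum $C_i'\subset C_i$ of span $\varepsilon^iL$. Put $C_{k+1}'=K_+$. There are three cases.

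*(i) One of $K_-$, $K_+$ meets a non-zero integer translate of itself.* Then it contains a closing arc $e$. Take $C=C_1'$ or $C=C_k'$ respectively.

*(ii) We have $\#(K_+,K_-)\ge2$.* Since $\#(C_1',K_-)=0$, there is $i\le k$ with
$$\#(C_i',K_-)\le1<\#(C_{i+1}',K_-).$$
So $C_{i+1}'$ meets $K_-+w$ and $K_-+w'$ for some $w\ne w'$. Join these two arcs by a path $\sigma$ in a small neighbourhood of $C_{i+1}'$, chosen so that $\sigma\perp C_i'$ and $|\sigma|\le|C_{i+1}'|+R$. The set $(K_-+w)\cup\sigma\cup(K_-+w')$ contains an arc $e$ from $z+w$ to $z+w'$. It satisfies $\#(C_i',e)\le2$ and
$$|e|\le|C_{i+1}'|+5R\le7\varepsilon^{i+1}L.$$
Take $C=C_i'$.

*(iii) Neither (i) nor (ii) holds.* Since both $K_\pm$ contain $z$, the set $K_-\cup K_+$ is disjoint from its non-zero integer translates. Follow $K_-$ from its far end until it first meets $K_+$, at a point $o$. Then follow $K_+$ from $o$ to its far end. Lemma 6 applies to this arc. It gives $e$ and $C\subset K_+$ satisfying (5).

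*Step 4: the height function.* Replace $e$ by a minimal closing subarc. This preserves (5). Let $p$ and $\Delta$ be the associated vector and line. Then $C$ meets at most $10^6$ distinct translates of $\Delta$. If $p$ were vertical, $C$ would meet at least $|C|-|e|-1$ of them, which is impossible for large $s$. So $e$ defines a height function $H$ of size $|e|\le s$, and $\operatorname{osc}_CH\le10^6+1$.

Let $K$ be a stable piece with $|K|\le|C|/2$. It is joined to $C$ by a chain of at most eight relations,
$$C\perp C_i\perp\dots\perp C_k=A_L^-\perp A_L^+\perp K,$$
where $A_L^+$ is omitted if $K\perp A_L^-$. Replace the $j$-th intermediate term by a subcontinuum of span $|C|-3j|e|$. Since $24|e|\le|C|/2$, Lemma 2(b) applies at every step. It gives $\operatorname{osc}_KH\le10^6+33$.

Now apply Lemma 4(a) at the scale $|C|/2$. It gives $\omega_H(n)\le3\cdot10^6$ for $0\le n\le R/(400D)$. The ratio $R/s$ is bounded below in terms of $D$, so subadditivity of $\omega_H$ completes the proof. ∎

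## 5. Almost invariant strips unfold

**Proposition 8.** *There is $m_2=m_2(D)$ with the following property. Let $T$ be early, and let $R$ be an integer with $200D\le R\le200DT$. Then there is an integer $R'$ with $1\le R'\le R/2$ and*
$$W(R)\le W(R')+m_2/R'.$$

*Proof.* Apply Proposition 7 with $s=R/(200D)$. Let $p=(q,q')$ be the class of the resulting height function $H$, so that $q\le s$. Put
$$\ell=\ell_p,\qquad R'=65Dq\le R/2.$$
We have $\operatorname{osc}_\rho(q\ell)=\lim\omega_H(n)/n\le m_1/s$. On the other hand, $\ell(v_+-v_-)=(\theta-q'/q)\,x(v_+-v_-)$. So $|\theta-q'/q|\le m_1/(4qs)$, and
$$|\operatorname{osc}_K\ell-\operatorname{osc}_KY|\le50Dm_1/q\qquad\text{whenever }|K|\le R.\tag{6}$$

*Step 1: two stable pieces in one strip.* Let $L=8R$. Then $\omega_H(3L)\le m_1(1+4800D)$. By (4), there are an integer $m=m(D)$ and integer translates $A^\pm$ of $A_L^\pm$ with
$$A^\pm\subset\{1\le H\le m-1\},\qquad[-3R,3R]\subset x(A^\pm)\subset[-L,L].$$
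The second condition is arranged by translating by multiples of $p$.

Put $G=F^{32q}$. For $i\ge0$, define
$$H_i=H\circ G^{-i},\qquad S_i=\{0\le H_i\le m\}.$$
Then $G^iA^\pm\subset S_i$, and $S_i/\mathbb Zp$ is a compact annulus.

A *crosscut* of $S_i$ is an arc that joins its two boundary lines and otherwise lies in its interior. Every vertical line contains a crosscut. If $c$ is a vertical crosscut, then the arcs $c+jp$, $j\in\mathbb Z$, are disjoint. Each of them separates $S_i$, and they occur along $S_i$ in the order of $j$.

Let $P=\lfloor2R/q\rfloor$. For $0\le i\le P$, consider the following property.

> $(\mathrm P_i)$: there is a vertical crosscut $c$ of $S_i$ such that both $G^iA^+$ and $G^iA^-$ meet $c+jp$ for all $|j|\le P-i$.

Property $(\mathrm P_0)$ holds by Lemma 2(a), with $c\subset\{x=0\}$.

If $n>2L$, then by (3) the sets $F^nA^+$ and $F^nA^-$ lie strictly on opposite sides of $\{x=0\}$. They cannot meet a common vertical segment. So $(\mathrm P_i)$ fails for $i=\lfloor R/(2q)\rfloor+1$, and this number is at most $R/q-1$.

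We can therefore fix $i$, with $1\le i\le R/q-1$, such that $(\mathrm P_{i-1})$ holds and $(\mathrm P_i)$ fails. Then $P-i\ge R/q$, so $|G^{i-1}A^\pm|\ge2R$. Hence
$$|G^iA^\pm|\ge2R-64Dq\ge R+q.\tag{7}$$

*Step 2: $S_i$ contains an arc $e'$ whose endpoints differ by $p$, with $|e'|\le64Dq$.* Let $c$ be the crosscut given by $(\mathrm P_{i-1})$. Then $Gc$ is a crosscut of $S_i$ of span at most $64Dq$. Let $c'$ be any vertical crosscut of $S_i$.

Suppose that $Gc$ meets at most one of the arcs $c'+jp$. After translating $c'$ by a multiple of $p$, the arc $Gc$ lies strictly between $c'-p$ and $c'+p$ in $S_i$. Each of the connected sets $G^iA^\pm$ meets both $Gc-(P-i+1)p$ and $Gc+(P-i+1)p$. These two arcs are separated in $S_i$ by every $c'+jp$ with $|j|\le P-i$. So $(\mathrm P_i)$ holds, a contradiction.

Therefore $Gc$ meets two of the arcs $c'+jp$, and hence two consecutive ones. The union of $Gc$ with these two vertical segments has the same span as $Gc$. It contains the required arc $e'$.

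*Step 3: a short piece realizes almost the whole width of $S_i$.* Choose $w\in\mathbb Z^2$ with $q\ell(w)=m+1$, and put $\mu=\ell(w)=(m+1)/q$. Then $H_i>m$ on $e'+w+\mathbb Zp$, and $H_i<0$ on $e'-w+\mathbb Zp$. Write $\ell(e')=[a,b]$. We claim that
$$\ell(S_i)\subset[a-\mu,\ b+\mu].\tag{8}$$
Suppose that a point of $S_i$ has $\ell>b+\mu$. Join it by an arc, within the topological half-plane $\{H_i\le m\}$, to a point with $\ell<a+\mu$. By Lemma 1(a), this arc meets the continuum $\bigcup_{|j|\le N}(e'+w+jp)$ for large $N$. This is impossible, since $H_i>m$ there. The lower bound is symmetric.

By (7) and (T1), there is a continuum $\tau\subset G^iA^+$ of span $R'$. It is a stable piece contained in $S_i$, and $R'\ge|e'|+q$.

Translate $e'-w$ by a multiple of $p$ so that its $x$-range lies in $x(\tau)$. Attach a downward ray at a point where $\ell=a-\mu$, and an upward ray at a point where $\ell=b-\mu$. The arc misses $S_i$, and by (8) so does the downward ray. By (T2), $\tau$ meets the upward ray. Thus $\max_\tau\ell\ge b-\mu$. Using $e'+w$ in the same way gives $\min_\tau\ell\le a+\mu$. With (8), this yields
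$$\operatorname{osc}_{S_i}\ell\le\operatorname{osc}_\tau\ell+4\mu.\tag{9}$$

*Step 4: the recursion.* Let $K$ be any stable piece of span at most $R$. It is $\perp$ to one of the sets $G^iA^\pm\subset S_i$. By (7), Lemma 1(c) and (9),
$$\operatorname{osc}_K\ell\le\operatorname{osc}_\tau\ell+(4m+5)/q.$$
Applying (6) to $K$ and to $\tau$ gives
$$W(R)\le W(R')+(4m+5+100Dm_1)/q.$$
Take $m_2=65D(4m+5+100Dm_1)$. ∎

## 6. Proof of Theorem A

Let $T$ be early. Start from $R=200DT$, and apply Proposition 8 repeatedly until the scale falls below $200D$. The successive scales are positive integers, each at most half the preceding one. So their reciprocals sum to at most $2$, and
$$W(200DT)\le W(200D)+2m_2.$$
The right side is bounded in terms of $D$. By Lemma 4(b), there is $m_3=m_3(D)$ such that
$$T\text{ early}\quad\Longrightarrow\quad\Omega(10T)\le m_3.\tag{10}$$
We may assume that $m_3\ge4D$, so that $m_3\ge\Omega(1)$.

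Suppose that $M^*>4m_3+24D+16$. Then $T=1$ is early. By (10), if $T$ is early then so is $10T$. Hence $\omega_Y(n)\le m_3$ for all $n\ge0$. By (2), $M^*\le m_3$, a contradiction.

Therefore $M^*\le4m_3+24D+16$. By the normalization in Section 2, this proves Theorem A. ∎

For $n\ge0$, Corollary B is Theorem A applied to $u$ and $-u$. The case $n<0$ follows by applying the case $-n$ at the point $F^nz$. Corollary C follows from Corollary B and the theorem of [PS] stated in the introduction.
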